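\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\E}{\mathbb E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\fer}{\mathrm{fer}}
\newcommand{\bos}{\mathrm{bos}}
\title{Convergent Bosonization of 2-Dimensional Fermion Models\\ with Several Species}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study $N$ species of massive Dirac fermions in two dimensions with an arbitrary matrix of current couplings. We find the necessary and sufficient condition for the mass expansion to be absolutely integrable, term by term, after subtraction of vacuum terms. Under this condition, and with the masses confined to a bounded region, the expansion converges for all complex masses. Its sum is the continuum limit of an $N$-component sine-Gordon model. The equality covers the fermion fields as well as the currents and densities, and for the currents it extends to infinite volume. For two species which interact only with each other, the condition is $|g|<(\sqrt5-1)\pi$. For one species it is the whole range $0<\beta^2<8\pi$.
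\end{abstract}

\section{Introduction}

Sakamoto and Heike \cite{SH} considered two massive fermions coupled by $\frac12 g\,j_{1\mu}j_2^\mu$, with no interaction within a species. They matched its mass expansion, order by order and with a cut-off understood, to that of two bosons with a potential $\cos\beta_+\Phi_+\cos\beta_-\Phi_-$. Sakamoto and Fukuoka \cite{SF} treated $N$ species in the same way. The two-species model and its bosonization also appear in the work of Bukhvostov and Lipatov \cite{BL}; see \cite{Sal} for its integrable version.

Such arguments follow Coleman \cite{Col}. They establish an equivalence only if the terms exist without a cut-off and the series converges. For one species, rigorous equivalences are known for $\beta^2<4\pi$ with an added boson mass \cite{FS}, and for small masses in finite volume at $\beta^2=4\pi$ \cite{Dim} or near it \cite{BFM}. Bauerschmidt and Webb \cite{BW} treated all masses and infinite volume, for fermion bilinears at the free point $\beta^2=4\pi$.

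More is known about the one-component boson model itself. Its renormalized partition function is entire in the activity for $\beta^2<6\pi$ \cite{BW,Vih}, and the extension to $8\pi$ is left open in \cite{Vih}. For all $\beta^2<8\pi$, ultraviolet stability was shown in \cite{NRS}, and the measure has been constructed for real activity by Pelai\v c \cite{Pel} and by Bonnefont, Rajam\"aki and Vargas \cite{BRV}. Meyer \cite{Mey} controls each order of perturbation theory in that range. Analyticity at small activity is asserted in \cite{DH}, but a gap in that proof is reported in \cite{Pel}.

In this article we prove convergence and equivalence for any number of species, for all masses, and for every coupling matrix for which vacuum subtractions suffice. We determine these matrices exactly. With several species it is not enough that the mass terms be relevant. The result includes Mandelstam's formula \cite{Man} for the fermion fields, which lie outside the neutral sector considered in \cite{SH}. As in \cite{Col,SH}, the massive fermion model is defined by expanding about the exact massless solution.

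Section 2 recalls that solution, \S3 states the results, and \S4 applies them to the models of \cite{SH,SF}. The proofs are in the appendices.

We work in Euclidean space with $\gamma_1=\sigma_x$, $\gamma_2=\sigma_y$, $\gamma_5=i\gamma_1\gamma_2$ and $\epsilon_{12}=1$. The unit vectors of $\mathbb R^N$ are $e_a$. For an integer vector we put $|Q|=\sum_a|Q_a|$, and $QKQ'$ means $\sum Q_aK_{aa'}Q'_{a'}$.

\section{Model}

The Lagrangian is
\begin{equation}
{\cal L}=\sum_{a=1}^N\bar\psi_a\{\gamma_\mu(\partial_\mu+iB_{a\mu})-m_a(x)\}\psi_a
+\frac12\sum_{a,a'}G_{aa'}J_{a\mu}J_{a'\mu},\qquad J_{a\mu}=\bar\psi_a\gamma_\mu\psi_a .
\end{equation}
Here $G$ is real and symmetric, and $1+G/\pi$ is positive definite. We put
\begin{equation}
K=(1+G/\pi)^{-1},\qquad \Delta_a=K_{aa},\qquad \delta_a=2-\Delta_a .
\end{equation}
The model of \cite{SH} has $N=2$, $G_{11}=G_{22}=0$ and $G_{12}=g/2$.

The masses are bounded complex functions supported in a bounded set $\Lambda$. The source of the currents is $B_{a\mu}=\epsilon_{\mu\nu}\partial_\nu b_a$. We assume that $f=\nabla^2b/2\pi$ is smooth, compactly supported and of integral zero, and that $b\to0$ at infinity. It may be complex.

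Let $\Psi=\Psi_1(y_1)\cdots\Psi_q(y_q)$, $q\ge0$, be a product of chiral components of the fields $\psi_a$, $\bar\psi_a$ at distinct points. Give each factor two labels:
\begin{itemize}
\item $\alpha_k=\pm e_a/2$, according as $\gamma_5=\pm1$;
\item $w_k=-e_a$ for $\psi_a$, and $w_k=e_a$ for $\bar\psi_a$.
\end{itemize}
We assume $\sum w_k=0$, since otherwise the correlations vanish. The density $O_a^\sigma=\frac12\bar\psi_a(1+\sigma\gamma_5)\psi_a$, $\sigma=\pm1$, has $\alpha=\sigma e_a$ and $w=0$.

We recall the standard solution at $m=0$ \cite{Kla,FGS}. The interaction is generated by adding to $B$ a Gaussian field $\epsilon_{\mu\nu}\partial_\nu\varphi+\partial_\mu\chi$, where $\varphi$ and $\chi$ each have propagator $G/{\bf k}^2$. A chiral and gauge rotation removes the vector field and multiplies each operator by $\exp\{2\alpha\cdot(\varphi+b)+iw\cdot\chi\}$. Its gauge-invariant Jacobian is Schwinger's factor \cite{Sch}, $\exp\{-\frac1{2\pi}\int(\nabla(\varphi+b))^2\}$. With this weight, $\varphi+b$ has mean $Kb$ and propagator $\pi(1-K)/{\bf k}^2$. The remaining free correlations are Cauchy determinants. After the self-contractions are absorbed in the normalization of the operators, one has
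\begin{align}
\Big\langle\Psi\,e^{-i\int B\cdot J}\prod_iO^{\sigma_i}_{a_i}(x_i)\Big\rangle_0
={}&T(y)\,e^{-\frac1{2\pi}\int\nabla bK\nabla b}\;{\bf 1}\Big[\sum_u\alpha_u=0\Big]
\prod_i\frac{e^{i\sigma_i\vartheta_{a_i}(x_i)}}{2\pi}\nonumber\\
&\times\prod_ue^{2\alpha_uKb(z_u)}\prod_{u<v}|z_u-z_v|^{2\alpha_uK\alpha_v}. \label{massless}
\end{align}
The points $z_u$ run over all the $x_i$ and $y_k$, and
\begin{align}
\vartheta(x)&=\sum_kw_k\arg(x-y_k),\\
T(y)&=\pm(2\pi)^{-q/2}\prod_{k<l}|y_k-y_l|^{w_kK^{-1}w_l/2}\,
e^{i(\alpha_k\cdot w_l+\alpha_l\cdot w_k)\arg(y_k-y_l)} .
\end{align}
The sign is that of the free theory and depends only on the types and order of the $\Psi_k$. For $q=0$ we have $T=1$ and $\vartheta=0$. We take (\ref{massless}), at distinct points, as the definition of the massless model.

\section{Perturbative expansion}

For $n=(n_1,\dots,n_N)$, a term of degree $n$ is an expression
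\[
\int F_n(x)\prod_im_{a_i}(x_i)\,d^2x_i
\]
with $n_a$ points of species $a$. Its kernel $F_n$ is taken symmetric within each species. Products, exponentials and logarithms of series of such terms are defined on the kernels, so they make sense even when the integrals diverge.

The mass expansion $Z^\fer(\Psi,B)$ is the series whose kernels are (\ref{massless}), summed over the $\sigma_i$ and divided by $\prod n_a!$. Let $[\,\cdot\,]_\le$ denote the part of a series with $n\cdot\delta\le2$. We subtract the vacuum terms of these degrees:
\begin{equation}
\cG(\Psi,B)=e^{-P^\fer}Z^\fer(\Psi,B),\qquad P^\fer=[\log Z^\fer(1,0)]_\le . \label{G}
\end{equation}
No cut-off appears in this definition.

Let us first look at the lowest order. With $\lambda=2Kb$, the term of degree $2e_a$ in $\log Z^\fer(1,B)-\log Z^\fer(1,0)$ is
\begin{equation}
\frac1{4\pi^2}\int d^2x\,d^2x'\,m_a(x)m_a(x')\,
\frac{\cosh(\lambda_a(x)-\lambda_a(x'))-1}{|x-x'|^{2\Delta_a}} . \label{second}
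\end{equation}
It converges for all $\lambda$ exactly when $\delta_a>0$. At higher orders, $|Q|$ densities can merge into an operator of chiral charge $Q$ and dimension $QKQ$. The power counting of conformal perturbation theory \cite{Zam} then suggests the condition
\begin{equation}
\begin{gathered}
\delta_a>0\quad\text{for all }a,\\
D(Q):=\sum_a|Q_a|\delta_a+QKQ-2>0\quad\text{for all }Q\in\mathbb Z^N\text{ with }|Q|\ge2 .
\end{gathered}\label{H}
\end{equation}
Since $K>0$, only finitely many $Q$ need to be checked.

We now define the boson model, whose kinetic term is $\frac1{8\pi}\nabla\phi K^{-1}\nabla\phi$. Fix a smooth, radial, positive-definite function $c$ on $\mathbb R^2$, with $c(0)=1$ and $c(x)=0$ for $|x|\ge1$. Let $\xi_{\eta,R}$ be the centred $\mathbb R^N$-valued Gaussian field with covariance
\begin{equation}
\Gamma_{\eta,R}(x)=2K\int_\eta^Rc(x/s)\,\frac{ds}s .
\end{equation}
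Its Fourier transform increases to $4\pi K/{\bf k}^2$ as $\eta\to0$ and $R\to\infty$. We have $\Gamma_{\eta,R}(0)=2K\log(R/\eta)$. For $|x|\ge\eta$ and $R\to\infty$ we have $\Gamma_{\eta,R}(x)=2K\log(c_0R/|x|)+o(1)$, where $\log c_0=\int_0^1(c(u)-1)\,du/u$. With $\phi=\xi_{\eta,R}$, put
\begin{align}
Z^\bos(\Psi,B)=T(y)\,\E\Big[&e^{i(f,\phi)}\prod_k(c_0\eta)^{-\alpha_kK\alpha_k}e^{i\alpha_k\cdot\phi(y_k)}\nonumber\\
&\times\exp\Big\{\sum_a\frac{(c_0\eta)^{-\Delta_a}}\pi\int m_a\cos(\phi_a+\vartheta_a)\,d^2x\Big\}\Big] \label{ZB}
\end{align}
and $P^\bos=[\log Z^\bos(1,0)]_\le$. The expectation (\ref{ZB}) is finite for all $m$.

At distinct points, and with $A=\sum\alpha_u$,
\[
\E\prod_u(c_0\eta)^{-\alpha_uK\alpha_u}e^{i\alpha_u\cdot\phi(z_u)}
=(c_0R)^{-AKA}\Big(\prod_{u<v}|z_u-z_v|^{2\alpha_uK\alpha_v}+o(1)\Big).
\]
The factor $e^{i(f,\phi)}$ shifts $\phi$ by $\theta=i\Gamma_{\eta,R}f$ and supplies the constant $e^{-(f,\Gamma_{\eta,R}f)/2}$. Since $\hat f(0)=0$, dominated convergence in momentum space shows that $\theta$ and $\nabla\theta$ are uniformly bounded, that $\theta\to-2iKb$, and that the constant tends to the one in (\ref{massless}). Consequently
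\begin{equation}
\text{each kernel of }e^{-P^\bos}Z^\bos(\Psi,B)\text{ tends almost everywhere to that of }\cG(\Psi,B). \label{pointwise}
\end{equation}
This is the order-by-order equivalence. Our main result is that it can be integrated and summed.

\begin{theorem}
{\rm(a)} Assume {\rm(\ref{H})}. For every $\Psi$, $B$, $\Lambda$ and every $r<\infty$,
\begin{equation}
\sum_nr^{|n|}\int_{\Lambda^{|n|}}|\cG_n(\Psi,B)|<\infty .
\end{equation}
Thus $\cG(\Psi,B)$ is an entire function of the masses. Uniformly for $\sup|m_a|\le r$,
\begin{equation}
\lim_{\eta\to0,\ R\to\infty}e^{-P^\bos}Z^\bos(\Psi,B)=\cG(\Psi,B).
\end{equation}
For real masses $\cG(1,0)>0$, and hence
\begin{equation}
\frac{\cG(\Psi,B)}{\cG(1,0)}=\lim_{\eta\to0,\ R\to\infty}\frac{Z^\bos(\Psi,B)}{Z^\bos(1,0)} . \label{ratio}
\end{equation}

{\rm(b)} If {\rm(\ref{H})} fails, there is no series $P$, independent of $B$, such that all kernels of $e^{-P}Z^\fer(1,B)$ are locally integrable for all real $B$.
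\end{theorem}

Because the masses need not be small compared with the inverse size of $\Lambda$, the volume cut-off can also be removed.

\begin{theorem}
Assume {\rm(\ref{H})}. Let each $m_a$ be a fixed non-negative constant on $\Lambda$, let $\Psi=1$, and let $B$ be real. As $\Lambda$ exhausts $\mathbb R^2$, the common value {\rm(\ref{ratio})} increases to a limit which is invariant under translations and rotations. All smeared current correlation functions converge as well. If all $m_a>0$ and $B\ne0$, the limit is strictly larger than its massless value.
\end{theorem}

Theorem 1(a) is proved in Appendix A. Theorems 1(b) and 2 are proved in Appendix B.

\section{Discussion}

Theorem 1 gives the following operator correspondences at arbitrary mass:
\begin{align}
J_{a\mu}&\ \Longleftrightarrow\ \frac1{2\pi}\epsilon_{\mu\nu}\partial_\nu\phi_a,\\
\bar\psi_a\psi_a&\ \Longleftrightarrow\ \frac1\pi(c_0\eta)^{-\Delta_a}\cos\phi_a,\\
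\Psi_k&\ \Longleftrightarrow\ (c_0\eta)^{-\alpha_kK\alpha_k}e^{i\alpha_k\cdot\phi}\times(\text{a vortex of winding }2\pi w_k).
\end{align}
The $m_a(x)$ are independent sources, so the second relation holds for each species separately. In \cite{SH} only the sum over species was identified.

For $N=1$ we have $K=\beta^2/4\pi$ and $D(Q)=(|Q|-1)(2+K|Q|)$. Thus (\ref{H}) is $\beta^2<8\pi$, or $G>-\pi/2$.

Next let $N\ge2$, $G_{aa}=0$ and $G_{aa'}=g/2$ for $a\ne a'$. We claim that (\ref{H}) is equivalent to
\begin{equation}
\frac12\Big(1-\sqrt{\frac{N+3}{N-1}}\Big)<\frac g{2\pi}<\frac{N-4+\sqrt{N^2+8N}}{4(N-1)} . \label{window}
\end{equation}
Put $\gamma=g/2\pi$. Positivity of $K$ means $-1/(N-1)<\gamma<1$, and
\[
QKQ=k_0\sum_aQ_a^2-k_1\Big(\sum_aQ_a\Big)^2,\qquad
k_0=\frac1{1-\gamma},\quad k_1=\frac{\gamma k_0}{1+(N-1)\gamma}.
\]
All species have $\Delta=k_0-k_1$. Write $j=|Q|$.

Suppose $\gamma\ge0$. Then $D(Q)\ge(j-1)(2-jk_1)$, with equality at $Q=(1,\dots,1)$. So $Nk_1<2$ is necessary, and it gives $D>0$ for $2\le j\le N$. It also gives $\Delta<2$, because $\Delta\le k_0<2$ for $\gamma<1/2$ and $\Delta\le Nk_1$ for $\gamma\ge1/2$. For $j>N$ use
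\[
D(Q)\ge j(2-\Delta)-2+j^2(k_0-Nk_1)/N .
\]
The right side increases with $j$ and equals $D(1,\dots,1)$ at $j=N$. Hence (\ref{H}) is equivalent to $Nk_1<2$.

Suppose $\gamma<0$. Then $D(Q)\ge j(2+k_1)-2$, with equality at $Q=e_1-e_2$. So $k_1>-1$ is necessary. It gives $D>0$ for $j\ge2$, and also $\Delta<2$ since $k_0<1$. Solving the two quadratic inequalities for $\gamma$ yields (\ref{window}).

For two species the range is
\begin{equation}
|g|<(\sqrt5-1)\pi .
\end{equation}
Here $\Delta=1/(1-\gamma^2)\ge1$, so a vacuum subtraction is needed at every $g$. The mass term is relevant for $|g|<\sqrt2\,\pi$. In the interval $(\sqrt5-1)\pi\le|g|<\sqrt2\,\pi$ the expansion nevertheless diverges term by term, because densities of different species merge into $\cos(\phi_1+\phi_2)$ or $\cos(\phi_1-\phi_2)$.

For equal masses and canonically normalized fields, the potential is proportional to $\cos\beta_+\Phi_+\cos\beta_-\Phi_-$ with
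\begin{equation}
\beta_\pm^2=\frac{4\pi^2}{2\pi\pm g}.
\end{equation}
Ref.~\cite{SH} uses a Jacobian different from Schwinger's and obtains $\beta_\pm^2=\pi(3g\pm2\pi)/(g\pm\pi)$. Our proofs involve only $K$, so they apply to either parametrization wherever $K>0$. With the gauge-invariant one, no boson decouples at $g=2\pi/3$. At $g=0$ both give two sine-Gordon models at the free fermion point.

Some questions are not settled here. We have not derived (\ref{G}) from a Grassmann integral with a momentum cut-off, which is done in \cite{BFM} for bilinears of one weakly coupled species. Theorem 2 does not cover the fermion fields, and it does not assert a mass gap.

\appendix
\section{Bounds on the $n$-th order terms}

We use the polymer method of Brydges and Yau \cite{BY}. The decomposition by charge and the imaginary shift of the field are taken from Dimock and Hurd \cite{DH}; see \cite{Pel} for a version with finite-range covariances. We add three devices:
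\begin{itemize}
\item Each degree in the masses has its own bound, and the degree limits the size of a polymer.
\item The ratio of successive scales is a small negative power of the scale, so logarithmic losses are harmless.
\item Kernels are bounded in $L^p$ with $p>1$, so that (\ref{pointwise}) implies convergence in $L^1$.
\end{itemize}

\subsection{Degrees and exponents}

Enlarge $\Lambda$ to a square containing the $y_k$. Introduce commuting variables $t_k$ with $t_k^2=0$, and put
\begin{align}
V(\phi)&=\sum_a\frac{(c_0\eta)^{-\Delta_a}}\pi\int m_a\cos\phi_a\,d^2x
+\sum_kt_k(c_0\eta)^{-\alpha_kK\alpha_k}e^{i\alpha_k\cdot\phi(y_k)},\label{V}\\
\cZ_\ell(\phi)&=\E\,e^{V(\phi+\xi_{\eta,\ell})}.
\end{align}
With the convention $\vartheta(y_k)=0$, $Z^\bos(\Psi,B)$ is $T(y)e^{-(f,\Gamma_{\eta,R}f)/2}$ times the coefficient of $t_1\cdots t_q$ in $\cZ_R(\theta+\vartheta)$.

In this appendix a degree $n$ has $N+q$ components, where $n_{N+k}\in\{0,1\}$ is the power of $t_k$. If $n_{N+k}=1$ we say that $n$ has the \emph{mark} $k$. Put $\delta_{N+k}=-\alpha_kK\alpha_k$. Call $n$ \emph{low} if $n\cdot\delta\le2$. There are finitely many low degrees, and we let $n_0$ bound their $|n|$. Low degrees with two or more marks will not occur. For all other $n$ with $|n|\ge2$ define
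\begin{equation}
\rho(n)=\begin{cases}
2,&n\text{ not low},\\
\max\{0,\ \max_{Q\ne0}(2-QKQ)\},&n\text{ low and unmarked},\\
-\min_Q(Q+\alpha_k)K(Q+\alpha_k),&n\text{ low with the single mark }k.
\end{cases}
\end{equation}
Here $Q\in\mathbb Z^N$ and $|Q_a|\le n_a$. Taking $Q=0$ in the last line shows that $\rho\ge-1/2$.

We claim that $n\cdot\delta>\rho(n)$. The first case is immediate. The second follows from (\ref{H}) when $|Q|\ge2$, and from $n\cdot\delta>\delta_a$ when $Q=\pm e_a$. In the third case let $2\alpha_k=\pm e_a$ and $d=\sum_{a'\le N}n_{a'}\delta_{a'}>0$. We need
\[
d+QK(Q+2\alpha_k)>0 .
\]
This is clear if $Q+2\alpha_k=0$. Otherwise, since $D$ vanishes on the vectors $\pm e_{a'}$,
\[
0\le D(Q+2\alpha_k)\le d+QKQ+4\alpha_kKQ .
\]
Averaging this with $0<d+QKQ$ proves the claim.

Since $n\cdot\delta$ grows linearly with $|n|$, we can fix $\tau\in(0,1)$ such that $\delta_a\ge3\tau$ for $a\le N$, and $n\cdot\delta-\rho(n)\ge3\tau|n|$ wherever $\rho$ is defined. Put
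\[
\omega(n)=n\cdot\delta-\tau(2|n|-1).
\]
Then
\begin{equation}
\omega(n)\ge\rho(n)+\tau|n|,\qquad
\sum_{i=1}^s\omega(n^{(i)})=\omega\Big(\sum_in^{(i)}\Big)+\tau(s-1). \label{omega}
\end{equation}
Also $\omega(n)\ge\tau|n|$ for every unmarked $n$.

Define $p>1$ by $2/p=2-\tau/2$, and let $\|\cdot\|$ be the $L^p$ norm of a kernel. The kernel of a product is a symmetrized tensor product, so $\|FF'\|\le\|F\|\,\|F'\|$. Constants $C$ below do not depend on $n$, $\eta$, $R$ or the scale $\ell$.

\subsection{Polymers and norms}

The first scale is $\ell=\eta$. The scale following $\ell$ is
\[
\ell'=L\ell,\qquad L=\lceil\ell^{-\tau/6}\rceil .
\]
We use only scales $\ell\le\ell_*$, where $\ell_*$ is small and independent of $\eta$. Fix $\nu\ge2$ with $(1-\tau/6)^\nu\le1/3$, and put $\kappa=|\log\ell|^{-\nu}$. At the next scale $\kappa'\ge3\kappa$.

An $\ell$-polymer $X$ is a union of $|X|$ closed squares $\square$ of the grid $\ell\mathbb Z^2$. Connectedness and disjointness refer to these closed sets. At most $C^j$ connected polymers of at most $j$ squares contain a given square. Let $\bar X$ be the smallest $\ell'$-polymer containing $X$. Put
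\[
I_\ell(X,\phi)=\sum_{\square\subset X}\ell^2\sup_\square|\nabla\,{\rm Re}\,\phi|^2,\qquad
W_\ell(X,\phi)=e^{\kappa I_\ell(X,\phi)} .
\]
If $X$ lies in an $\ell'$-polymer $U$, then $I_\ell(X,\phi)\le I_{\ell'}(U,\phi)$. Therefore
\begin{equation}
W_\ell(X,\phi)^2\,e^{\kappa I_{\ell'}(U,\phi)}\le W_{\ell'}(U,\phi). \label{Wstep}
\end{equation}

\begin{lemma}
There is $\kappa_0>0$ such that $\E\exp\{\kappa_0I_\ell(X,\xi_{\ell,R})\}\le2^{|X|}$ for all $X$ and all $R\ge\ell$. Hence, when $2\kappa\le\kappa_0$,
\begin{equation}
\E\,W_\ell(X,\phi+\xi_{\ell,R})\le2^{|X|}W_\ell(X,\phi)^2 . \label{Wgauss}
\end{equation}
\end{lemma}

\begin{proof}
By scaling take $\ell=1$. Sobolev's inequality on each square bounds $I_1(X,\xi)$ by $C$ times the squared $L^2(X)$ norm of the vector of derivatives of $\xi$ of orders $1$, $2$ and $3$. The Fourier transform of $\Gamma_{1,R}$ is at most $C|{\bf k}|^{-2}(1+|{\bf k}|)^{-8}$, uniformly in $R$. So the covariance operator $\cal T$ of that vector has norm at most $C$ and trace at most $C|X|$. The first claim follows from $\det(1-2t{\cal T})^{-1/2}\le e^{2t\,{\rm tr}\,{\cal T}}$, valid for $4t\|{\cal T}\|\le1$. The second follows from $I(\phi+\xi)\le2I(\phi)+2I(\xi)$.
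\end{proof}

We shall construct a representation
\begin{equation}
\cZ_\ell(\phi)=e^{\cE_\ell}\,\Xi_\ell(\phi),\qquad
\Xi_\ell(\phi)=\sum_{\{X_i\}}\prod_iF(X_i,\phi). \label{rep}
\end{equation}
The sum is over sets of mutually disjoint connected $\ell$-polymers, the empty set contributing $1$. The series $\cE_\ell$ is unmarked and independent of $\phi$ and $\Psi$. The series $F=\sum_{n\ne0}F_n$ will have three properties.
\begin{enumerate}
\item[(i)] $F_n(X)=0$ unless $|X|\le|n|$, every square of $X$ meets $\Lambda$, and $y_k\in X$ for every mark $k$.
\item[(ii)] The kernel of $F_n(X,\phi)$ is a finite sum of terms
\[
k(x)\exp\Big\{i\sum_i\sigma_i\phi_{a_i}(x_i)+i\sum_{\rm marks}\alpha_k\cdot\phi(y_k)\Big\},\qquad\sigma_i\in\{0,\pm1\}.
\]
Here $k(x)$ is bounded, and vanishes unless $x_i\in X$ whenever $\sigma_i\ne0$.
\item[(iii)] Unmarked terms are even in $\phi$, and have real kernels for real $\phi$.
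\end{enumerate}
By (i), all sums in a given degree are finite. Also by (i), low terms with two marks vanish once $2n_0\ell_*<\min_{k\ne l}|y_k-y_l|$. By (ii), $F_n$ is defined for complex and for discontinuous $\phi$.

Fix $h\ge1$ larger than $\sup|\theta|$, $\sup|\nabla\theta|$ and a constant $h_0$ specified below. Call a complex $C^1$ field \emph{admissible} on $X$ at scale $\ell$ if $|{\rm Im}\,\phi|\le h$ and $\ell|\nabla\,{\rm Im}\,\phi|\le h$ on $X$. Let $\phi^\sharp$ stand for either $\phi$ or $\phi+\vartheta$. Define
\[
\|F_n(X)\|_\ell=\sup\frac{\|F_n(X,\phi^\sharp)\|}{W_\ell(X,\phi)},
\]
where the supremum is over admissible $\phi$ and both choices of $\phi^\sharp$.

\begin{lemma}
If $\ell_*$ is small enough, then at every scale $\ell\le\ell_*$ there is a representation {\rm(\ref{rep})} with properties {\rm(i)--(iii)} such that
\begin{gather}
\|F_n(X)\|_\ell\le\ell^{\omega(n)},\label{main}\\
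\|(\cE_\ell)_n\|\le C(C\ell^\tau)^{|n|}\quad\text{if $n$ is not low}.\label{vac}
\end{gather}
\end{lemma}

\subsection{Proof of Lemma 2}

\paragraph{The first scale.}
Assign each $y_k$ to one square containing it, and split $V=\sum_\square V(\square)$. Take $\cE_\eta=0$ and $F(X)=\prod_{\square\subset X}(e^{V(\square)}-1)$. Then (\ref{rep}) and (i)--(iii) hold.

The indicator function of a square has norm $\ell^{2-\tau/2}$. So on admissible fields the $j$-th of the $N+q$ terms of $V(\square)$ has norm at most $C\ell^{\delta_j-\tau/2}\le\ell^{\delta_j-\tau}$. This is (\ref{main}) for $|n|=1$. For $|n|\ge2$, using $|X|\le|n|$,
\[
\|F_n(X)\|_\ell\le\prod_j\frac{(|X|\ell^{\delta_j-\tau})^{n_j}}{n_j!}
\le e^{(N+q)|n|}\ell^{\omega(n)+\tau(|n|-1)}\le\ell^{\omega(n)} .
\]

\paragraph{The recursion.}
Let $\xi=\xi_{\ell,\ell'}$ and $\Gamma=\Gamma_{\ell,\ell'}$, so that $\cZ_{\ell'}(\phi)=\E\cZ_\ell(\phi+\xi)$. Sort the terms in (ii) by their total charge $A=\sum\sigma_ie_{a_i}+\sum_{\rm marks}\alpha_k$, and write $F_n=\sum_AF_n^A$. The part $F_n^A(\phi)$ is the average of $e^{-iA\cdot\theta_0}F_n(\phi+\theta_0)$ over constants $\theta_0\in[0,2\pi]^N$. It therefore obeys (\ref{main}) too.

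For unmarked $n$ put $v_n(X)=\E F_n^0(X,\xi)$, and for marked $n$ put $v_n=0$. By (\ref{Wgauss}), $\|v_n(X)\|\le2^{|X|}\ell^{\omega(n)}$. Define $\cE_{\ell'}=\cE_\ell+\sum_Xv(X)$ and
\begin{equation}
F'(U,\phi)=\sum_{j+j'\ge1}\frac{(-1)^{j'}}{j!\,j'!}\sum_{X_1,\dots,X_j}\ \sum_{Y_1,\dots,Y_{j'}}
\E\Big[\prod_iF(X_i,\phi+\xi)\Big]\prod_iv(Y_i). \label{rec}
\end{equation}
The $X_i$ and $Y_i$ are connected $\ell$-polymers, the $X_i$ are mutually disjoint, and the union of all $\bar X_i$ and $\bar Y_i$ is $U$.

Expanding $e^{-\sum v(Y)}$ gives $e^{-\cE_{\ell'}}\cZ_{\ell'}=1+\sum_UF'(U)$. Different components of $U$ are at distance at least $\ell'$, so the restrictions of $\xi$ to them are independent. Hence $F'(U)$ factorizes over the components of $U$, which gives (\ref{rep}) at scale $\ell'$. Properties (i)--(iii) are inherited from (\ref{rec}).

If $n$ is not low, then $\omega(n)\ge2+\tau|n|$. Since $O(\ell^{-2})$ squares meet $\Lambda$, the increment of $\cE_n$ is at most $C(C\ell^\tau)^{|n|}$. Summing over the scales gives (\ref{vac}).

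For $|n|=1$ we have $v_n=0$ and $\Gamma(0)=2K\log L$. Thus $F'_n$ is again a term of (\ref{V}) restricted to one square, with $\eta$ replaced by $\ell'$, and (\ref{main}) holds as before.

For $|n|\ge2$ we shall prove
\begin{equation}
\|F'_n(U)\|_{\ell'}\le C^{|n|}\kappa^{-1}L^{\rho(n)}\ell^{\omega(n)} . \label{goal}
\end{equation}
Now $L$ grows as a power of $1/\ell$, while $\kappa^{-1}$ is a power of $|\log\ell|$. So $C\kappa^{-1}\le L^\tau$ for small $\ell_*$. By (\ref{omega}), (\ref{goal}) then implies (\ref{main}) at scale $\ell'$. In the rest of the proof $\phi$ is admissible on $U$ at scale $\ell'$.

\paragraph{Terms of (\ref{rec}) with $s=j+j'\ge2$ factors.}
There are at most $(2N+2q)^{|n|}$ ways to write $n$ as an ordered sum of non-zero degrees $n^{(i)}$. Given these, the $i$-th polymer can be chosen in at most $L^2|U|C^{|n^{(i)}|}$ ways. The $X_i$ are disjoint, so their weights $W_\ell$ multiply to the weight of their union. By (\ref{omega}), (\ref{Wstep}) and (\ref{Wgauss}), each product has norm at most $2^{|n|}\ell^{\omega(n)+\tau(s-1)}$.

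For small $\ell$ we have $L^5\ell^\tau\le1$, and hence $L^{2s}\ell^{\tau(s-1)}\le L^{-1}$. Also $\sum_{j,j'}|U|^{j+j'}/(j!\,j'!)\le e^{2|n|}$. These terms therefore contribute at most $C^{|n|}L^{-1}\ell^{\omega(n)}$, which is within (\ref{goal}).

\paragraph{Terms with one factor.}
They are
\begin{equation}
\sum_{X:\,\bar X=U}\big\{\E F_n(X,\phi^\sharp+\xi)-v_n(X)\big\}. \label{lin}
\end{equation}
If $n$ is not low, the same counting gives $C^{|n|}L^2\ell^{\omega(n)}$, as required.

Let $n$ be low. Then any two points of $X$ are joined within $X$ by a path of length at most $2n_0\ell$, and only finitely many charges $A$ occur. The number of polymers in (\ref{lin}) is at most $CL^2$ if $n$ is unmarked. It is at most $C$ if $n$ has a mark, by (i). Fix a point $x_0\in X$.

\paragraph{Charged parts, $A\ne0$.}
Put $\zeta(x)=(\Gamma(x-x_0)-\Gamma(0))A$. Then
\begin{equation}
\E F_n^A(X,\phi^\sharp+\xi)=L^{-AKA}e^{iA\cdot\phi(x_0)}\,
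\E F_n^A\big(X,\phi^\sharp-\phi(x_0)+\xi-\xi(x_0)+i\zeta\big). \label{shift}
\end{equation}
It suffices to check this for one exponential $e^{i(\varrho,\phi)}$, where $\varrho$ is a sum of point charges with total $A$. Let $\varrho'$ be $\varrho$ minus a charge $A$ at $x_0$. Then (\ref{shift}) is the identity
\[
(\varrho,\Gamma\varrho)=A\Gamma(0)A+2(\varrho,\zeta)+(\varrho',\Gamma\varrho').
\]

We have $|\nabla\Gamma|\le C\int_\ell^\infty ds/s^2=C/\ell$. So $|\zeta|$ and $\ell|\nabla\zeta|$ are bounded on $X$ by a constant independent of $L$ and $h$. We call this constant $h_0/2$. On $X$ we also have $|{\rm Im}(\phi-\phi(x_0))|\le2n_0h/L$ and $\ell|\nabla\,{\rm Im}\,\phi|\le h/L$. For $L\ge4n_0$ the field $\phi-\phi(x_0)+\xi-\xi(x_0)+i\zeta$ is therefore admissible on $X$ at scale $\ell$. By (\ref{Wgauss}), the norm of (\ref{shift}) is at most
\[
CL^{-AKA}\ell^{\omega(n)}W_\ell(X,\phi)^2 .
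\]
Multiply by the number of polymers and use (\ref{Wstep}). The result is within (\ref{goal}), by the definition of $\rho$. This covers all terms with one mark, since there $A=Q+\alpha_k\ne0$.

\paragraph{Neutral part.}
Here $n$ is unmarked. The function $H(\phi)=\E F_n^0(X,\phi+\xi)$ is even, is unchanged by adding a complex constant to $\phi$, and satisfies $H(0)=v_n(X)$. Let $d(X)$ be the distance from $X$ to the points $y_k$, with $d=\infty$ if $q=0$. Put
\[
u=\ell\sup_X|\nabla\phi|+\ell/d(X).
\]
We claim that
\begin{equation}
\|H(\phi^\sharp)-H(0)\|\le C\min(1,u^2)\,\ell^{\omega(n)}W_\ell(X,\phi)^2 . \label{neutral}
\end{equation}
If $u$ exceeds a fixed small constant, this follows from (\ref{Wgauss}).

Otherwise $X$ lies in a disc containing no $y_k$. By (ii) we may replace $\vartheta$ by a smooth branch there, and $|\nabla\vartheta|\le q/d(X)$ on $X$. The field $\tilde\phi=\phi^\sharp-\phi^\sharp(x_0)$ then satisfies $|\tilde\phi|\le C_1u$ and $\ell|\nabla\tilde\phi|\le C_1u$ on $X$. For complex $t$ with $|t|\le1/(C_1u)$, the field $t\tilde\phi$ is admissible and $W_\ell(X,t\tilde\phi)\le C$. So $t\mapsto H(t\tilde\phi)$ is an even analytic function, bounded in norm by $C\ell^{\omega(n)}$ on this disc. The Schwarz lemma at $t=1$ gives (\ref{neutral}).

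Finally we sum over the $O(L^2)$ polymers $X$:
\[
\sum_X\min(1,u^2)\le C\ell'^2\sup_U|\nabla\phi|^2+C\log L
\le C\kappa^{-1}e^{\kappa I_{\ell'}(U,\phi)} .
\]
The logarithm is the sum of $\min(1,\ell^2/d^2)$ over $O(L^2)$ grid squares. With (\ref{Wstep}), the neutral parts contribute at most $C\kappa^{-1}\ell^{\omega(n)}$. Since $\rho(n)\ge0$ here, (\ref{goal}) follows, and Lemma 2 is proved. \qed

\subsection{Removal of the cut-offs}

Fix $r$, and decrease $\ell_*$ until $r\ell_*^\tau$ is as small as needed below. Let $\eta\le\ell_*$ and $R\ge1$, and let $\ell$ be the last scale not exceeding $\ell_*$. Since $L\ell>\ell_*$, we have $\ell\ge\ell_*^2/4$. The number $M$ of squares meeting $\Lambda$ is thus bounded independently of $\eta$ and $R$. We have
\[
\cZ_R(\theta+\vartheta)=e^{\cE_\ell}\,{\cal Y},\qquad
{\cal Y}=\E\,\Xi_\ell(\theta+\vartheta+\xi_{\ell,R}).
\]

A set of disjoint connected polymers is determined by its union, so $\Xi_\ell$ has at most $2^M$ terms. The field $\theta+\xi_{\ell,R}$ is admissible. Lemmas 1 and 2 and (\ref{omega}) give $\|{\cal Y}_n\|\le C^{M+|n|}\ell^{\omega(n)}$ for $n\ne0$. Moreover $\omega(n)\ge\tau|n|$ for all but finitely many $n$. Hence $\cal Y$ is bounded, uniformly in $\eta$ and $R$, in the submultiplicative norm $\sum_nr^{|n|}\|{\cal Y}_n\|$.

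Let ${\cal Y}^0$ be the unmarked part of $\E\,\Xi_\ell(\xi_{\ell,R})$. It obeys the same bounds, and $Z^\bos(1,0)=e^{\cE_\ell}{\cal Y}^0$. Therefore
\begin{equation}
e^{-P^\bos}\cZ_R(\theta+\vartheta)
=\exp\big\{\cE_\ell-[\cE_\ell]_\le-[\log{\cal Y}^0]_\le\big\}\,{\cal Y}. \label{final}
\end{equation}
The series $\cE_\ell-[\cE_\ell]_\le$ is bounded by (\ref{vac}). The series $[\log{\cal Y}^0]_\le$ is a fixed polynomial in finitely many ${\cal Y}^0_n$. We conclude that for every $r$
\begin{equation}
\sup_{\eta\le\ell_*(r),\ R\ge1}\ \sum_nr^{|n|}\big\|\big(e^{-P^\bos}Z^\bos(\Psi,B)\big)_n\big\|<\infty . \label{uniform}
\end{equation}

By (\ref{pointwise}) and Fatou's lemma, $\cG$ obeys the same bound. On a set of finite measure, almost everywhere convergence and a uniform $L^p$ bound with $p>1$ imply convergence in $L^1$. So every kernel converges in $L^1$. By H\"older's inequality the $L^1$ norm of a kernel is at most $|\Lambda|^{(1-1/p)|n|}$ times its $L^p$ norm. Thus (\ref{uniform}), with a larger $r$, makes the tails of the series uniformly small. This proves the first two assertions of Theorem 1(a).

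It remains to prove positivity. Let $m$ be real with $\sup|m_a|\le r$, and let $q=0$. For small $\ell_*$ the series in (\ref{rep}) converge for every real $C^1$ field, and $\Xi_\ell=e^{-\cE_\ell}\cZ_\ell>0$. Consider the event that $\kappa I_\ell(\square,\xi_{\ell,R})\le1$ for all $M$ squares. By Lemma 1 it fails with probability at most $2Me^{-\kappa_0/\kappa}$. This is less than $1/2$ for small $\ell_*$, because $M\le C\ell^{-2}$ and $\kappa^{-1}\ge|\log\ell|^2$.

On this event, (i) and (\ref{main}) give $|F(X,\xi_{\ell,R})|\le(Cr\ell^\tau)^{|X|}$. Hence
\[
\sum_{X:\,X\cap X'\ne\emptyset}|F(X,\xi_{\ell,R})|\,e^{|X|}\le|X'|
\]
for every connected polymer $X'$. Under this condition, the theorem of Koteck\'y and Preiss \cite{KP} expresses $\log\Xi_\ell$ as a sum over clusters, in which those meeting $X'$ contribute at most $|X'|$ in total absolute value. Taking single squares for $X'$ gives $\Xi_\ell\ge e^{-M}$. So ${\cal Y}^0\ge e^{-M}/2$. By (\ref{final}), $e^{-P^\bos}Z^\bos(1,0)$ is bounded away from zero uniformly in the cut-offs. Thus $\cG(1,0)>0$, and Theorem 1(a) is proved. \qed

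\section{Necessity of the condition, and infinite volume}

\paragraph{Proof of Theorem 1(b).}
Suppose such a series $P$ exists. Products of locally integrable kernels in separate variables are locally integrable. Taking logarithms, we see that $\log Z^\fer(1,B)-\log Z^\fer(1,0)$ has locally integrable kernels. The function $\lambda=2Kb$ can be any real smooth function of compact support. Choosing $\lambda_a$ linear and non-constant near a point in (\ref{second}) gives $\delta_a>0$.

Next take disjoint closed discs $\Omega$ and $\Omega'$. Let $\lambda$ be a constant vector on $\Omega$ and zero on $\Omega'$. For points in $\Omega\cup\Omega'$, the kernel of the difference of logarithms is proportional to
\[
\sum_{Q'\ne0}(e^{\lambda\cdot Q'}-1)\,u_{Q'} .
\]
Here $u_{Q'}$ is the sum of the connected functions of the $O^{\sigma_i}_{a_i}$, at $B=0$, over chiralities with total charge $Q'$ in $\Omega$. The functions $e^{\lambda\cdot Q'}-1$ of $\lambda$ are linearly independent, so each $u_{Q'}$ is integrable. If each disc contains exactly $|Q'_a|$ points of species $a$, neutrality leaves only one choice of chiralities in $u_{Q'}$.

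Now let $|Q|\ge2$. Place $|Q_a|$ densities of species $a$ and chirality ${\rm sgn}\,Q_a$ in $\Omega$, and the opposite densities in $\Omega'$. Their full correlation is a sum of products of connected functions of neutral subsets. Each neutral subset is of the type just described, with some $Q'\ne0$. So the full correlation is integrable.

By (\ref{massless}), this correlation is comparable to a product of two positive functions, one for each disc. Each is homogeneous of degree $QKQ-\sum|Q_a|\Delta_a$ in $2(|Q|-1)$ relative coordinates. Integrability requires the sum of these two numbers to be positive, and that sum is $D(Q)$. Thus (\ref{H}) holds. \qed

\paragraph{Proof of Theorem 2.}
We use Ginibre's inequality \cite{Gin}, as was done for one component in \cite{FP,BW}. Let $\langle\cdot\rangle$ be the normalized boson expectation with cut-offs, with $q=0$ and $m_a(x)\ge0$. Write two independent copies of the Gaussian field as $\phi=\phi_++\phi_-$ and $\phi'=\phi_+-\phi_-$. Then $\phi_+$ and $\phi_-$ are independent and identically distributed. For any real linear functional $l$,
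\begin{align*}
\cos l(\phi)+\cos l(\phi')&=2\cos l(\phi_+)\cos l(\phi_-),\\
\cos l(\phi)-\cos l(\phi')&=-2\sin l(\phi_+)\sin l(\phi_-).
\end{align*}
Express the covariance of $\cos(f,\phi)$ and $\cos\phi_a(x)$ through the two copies and expand the exponential. Every term is a square with a non-negative coefficient. So $\langle e^{i(f,\phi)}\rangle=\langle\cos(f,\phi)\rangle$ is non-decreasing in each $m_a(x)$, and it is at most $1$.

Both properties pass to (\ref{ratio}). The limit in $\Lambda$ therefore exists and does not depend on the exhausting sequence. This gives its Euclidean invariance.

For real $\theta$, $\cZ_R(\theta)$ is a sum of positive Coulomb weights multiplied by phases, so $\cZ_R(\theta)\le\cZ_R(0)$. A real shift of the field then gives, for complex $t$,
\[
|\langle e^{it(f,\phi)}\rangle|\le\langle e^{-{\rm Im}\,t\,(f,\phi)}\rangle
\le\exp\Big\{\frac{({\rm Im}\,t)^2}{2\pi}\int\nabla bK\nabla b\Big\}.
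\]
By Vitali's theorem all derivatives at $t=0$ converge, first as the cut-offs are removed and then as $\Lambda$ grows. By polarization, these derivatives give all the current correlations.

Finally, let $B\ne0$ and all $m_a>0$. Some $\lambda_a$ is non-constant on some disc. By (\ref{second}), a small positive mass of species $a$ on that disc strictly increases (\ref{ratio}) above its massless value. Monotonicity gives the last assertion. \qed

\end{document}
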